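# Graphs of bounded merge-width are polynomially χ-bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the edges of a graph of radius-2 merge-width at most $k$ can be partitioned into $2k-1$ perfect graphs. Hence $\chi\le\omega^{2k-1}$, which settles the problem of Dreier and Toruńczyk on polynomial χ-boundedness of bounded merge-width classes. The exponent is optimal up to a constant factor. The radius is also optimal: there are triangle-free graphs of radius-1 merge-width at most 4 and arbitrarily large chromatic number, which answers a question of Bonamy and Geniet. We also show that the optimal exponent is $\Theta(k)$ for graphs of twin-width, clique-width or rank-width at most $k$.

## 1. Introduction

Graphs are finite, simple and nonempty. A *merge sequence* [DT] for $G=(V,E)$ is a sequence $(\mathcal P_1,R_1),\dots,(\mathcal P_m,R_m)$ such that:

1. Each $\mathcal P_i$ is a partition of $V$, $\mathcal P_1$ consists of singletons, $\mathcal P_m=\{V\}$, and $\mathcal P_{i+1}$ is coarser than or equal to $\mathcal P_i$.
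2. $R_1\subseteq\dots\subseteq R_m\subseteq\binom V2$. The pairs in $R_i$ are *resolved* at step $i$.
3. For any $A,B\in\mathcal P_i$, possibly equal, the pairs between $A$ and $B$ that are not in $R_i$ are all edges or all non-edges.

Let $B_i^r(v)$ be the ball of radius $r$ around $v$ in the graph $(V,R_i)$. The *radius-$r$ width* of the sequence is the maximum, over $i<m$ and $v\in V$, of the number of parts of $\mathcal P_i$ that meet $B^r_{i+1}(v)$. Its minimum over all merge sequences is $\operatorname{mw}_r(G)$. A class has *bounded merge-width* if $\operatorname{mw}_r$ is bounded on it for every $r$.

### Previous results

Bonamy and Geniet [BG, Theorem 1.2] proved that a graph with $\operatorname{mw}_2\le k$ and clique number $\omega$ satisfies
$$\chi\le(\omega+1)!\,k^{2\omega-2}. \tag{1}$$
To my knowledge, this is the best bound previously known. Two problems remained open.

- Are classes of bounded merge-width *polynomially* χ-bounded? This was asked in [DT] and is stated as Conjecture 1.3 in [BG].
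- Are classes of bounded $\operatorname{mw}_1$ χ-bounded? This is Question 1.4 in [BG]. It was recorded as still open in July 2026 [BDD].

Polynomial bounds were known for clique-width and twin-width. For clique-width $k$, Bonamy and Pilipczuk [BP] obtained a polynomial of degree $2^{2^{O(k\log k)}}$. They showed that degree $\Omega(\log k)$ is necessary and pointed out the gap; see also [NORS] for rank-width. For twin-width $k$, the exponential bound of [BGKTW] was made quasi-polynomial by Pilipczuk and Sokołowski [PS]. Bourneuf and Thomassé [BT] then obtained $O(\omega^{c_k})$ for some constant $c_k$. I know of no linear upper bound or superlogarithmic lower bound on the exponent for any of these parameters.

### New results

**Theorem 1.** *Let $k\ge1$. If $\operatorname{mw}_2(G)\le k$, then $E(G)$ can be partitioned into the edge sets of $2k-1$ perfect graphs. In particular,*
$$\chi(G)\le\omega(G)^{2k-1}.$$

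Thus every class of bounded merge-width is polynomially χ-bounded. A simpler form of the argument gives linear exponents for the older parameters.

**Theorem 2.** *The edges of $G$ can be partitioned into $q$ comparability graphs, and hence $\chi(G)\le\omega(G)^q$, where*

- *$q=k+1$ if $G$ has twin-width at most $k$;*
- *$q=k$ if $G$ has clique-width at most $k$;*
- *$q=2k+2$ if $G$ has rank-width at most $k$.*

The next theorem shows that linear exponents are necessary.

**Theorem 3.** *For all $s,w\ge1$ there is a graph $G_{s,w}$ with clique number $w$, clique-width at most $2s$, and*
$$\chi(G_{s,w})\ge\binom{w+s-1}{s}.$$
*It has rank-width at most $2s$, twin-width at most $4s-2$, and $\operatorname{mw}_r\le 2s$ for every $r$.*

For a given parameter, let $e(k)$ be the infimum of the numbers $e$ such that $\chi=O(\omega^e)$ on graphs whose parameter is at most $k$. Theorems 1–3 give $e(k)=\Theta(k)$ in all four cases.

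| Parameter | Lower bound on $e(k)$ | Upper bound on $e(k)$ |
|---|---|---|
| $\operatorname{mw}_r$, any $r\ge2$ | $\lfloor k/2\rfloor$ | $2k-1$ |
| twin-width | $\lfloor (k+2)/4\rfloor$ | $k+1$ |
| clique-width | $\lfloor k/2\rfloor$ | $k$ |
| rank-width | $\lfloor k/2\rfloor$ | $2k+2$ |

Finally, a bound at radius 1 does not imply χ-boundedness at all.

**Theorem 4.** *There are triangle-free graphs with $\operatorname{mw}_1\le4$ and arbitrarily large chromatic number.*

### Method and standard facts

We represent the graph by a tree and assign each edge to a tree node. We colour the nodes greedily so that the edges of each colour form a graph built by substitution from simple perfect graphs. Splitting the edges into graphs built by substitution is also the strategy of the delayed decompositions of [BT]. Here a single greedy colouring replaces their induction on the width. Parts contained in a radius-1 ball, which we call anchored, already play a role in [BG, Section 4].

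A vertex $w\notin A$ *splits* a set $A$ if it has both a neighbour and a non-neighbour in $A$. A *module* is a set that no vertex splits. Two disjoint modules are complete or anticomplete to each other, so a partition into modules has a well-defined quotient graph.

**Substitution theorem** (Lovász [L]). *If $V(H)$ is partitioned into modules that induce perfect graphs, and the quotient graph is perfect, then $H$ is perfect.*

We also use that comparability graphs are perfect. If $G$ is the union of spanning perfect subgraphs $G_1,\dots,G_q$, then the product colouring gives
$$\chi(G)\le\prod_j\chi(G_j)=\prod_j\omega(G_j)\le\omega(G)^q .$$
So in Theorems 1 and 2 it suffices to construct the edge partitions.

## 2. Proof of Theorem 1

Our quotient graphs will have the following form.

**Lemma 5.** *Suppose that $V(Q)$ is partitioned into independent sets $U,C_1,\dots,C_t$, and that $C_1,\dots,C_t$ are pairwise complete. Then $Q$ is perfect.*

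*Proof.* The hypothesis passes to induced subgraphs, so it suffices to show $\chi(Q)\le\omega(Q)$. We may assume that every $C_j$ is nonempty. If some $u\in U$ has a neighbour in every $C_j$, then $\omega(Q)\ge t+1\ge\chi(Q)$. Otherwise give $C_j$ colour $j$, and give each $u\in U$ the colour of a set $C_j$ in which it has no neighbour. Then $\chi(Q)\le t\le\omega(Q)$. ∎

Assume $|V|\ge2$, and fix a merge sequence for $G$ of radius-2 width at most $k$.

### Step 1: default neighbourhoods

Let $T_0$ be the rooted tree whose nodes are the pairs $(i,A)$ with $A\in\mathcal P_i$. For $i<m$, the parent of $(i,A)$ is $(i+1,A^+)$, where $A^+$ is the part of $\mathcal P_{i+1}$ containing $A$. The root is $(m,V)$, and we identify the leaf $(1,\{v\})$ with $v$. For a node $X=(i,A)$, write $t(X)=i$ and $V_X=A$.

Let $\sigma(i,A)$ be the union of all parts $B\in\mathcal P_i$, possibly including $A$, such that some edge between $A$ and $B$ is not in $R_i$. Then
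$$N(a)\,\triangle\,\sigma(i,A)\subseteq B^1_i(a)\qquad\text{for every }a\in A. \tag{2}$$
Indeed, if $w\notin B_i^1(a)$, then $aw$ is an unresolved pair. By condition 3, it is an edge exactly when $w\in\sigma(i,A)$.

Since $\sigma(X)$ is a union of parts of $\mathcal P_{t(X)}$, every node $X$ also satisfies
$$V_X\subseteq\sigma(X)\quad\text{or}\quad V_X\cap\sigma(X)=\varnothing. \tag{3}$$

Call a non-root node $(i,A)$ *anchored* if $A\subseteq B^1_{i+1}(z)$ for some $z\in V$. Every leaf is anchored.

**Lemma 6.** *If a non-root node $(i,A)$ is not anchored, then $\sigma(i,A)=\sigma(i+1,A^+)$.*

*Proof.* Suppose that $z$ belongs to exactly one of these two sets. For every $a\in A$, the set $N(a)$ disagrees at $z$ with one of them. By (2) and $R_i\subseteq R_{i+1}$, we get $z\in B^1_{i+1}(a)$. Thus $A\subseteq B^1_{i+1}(z)$, a contradiction. ∎

Let $T$ be the rooted tree consisting of the root and the anchored nodes, with the ancestor relation inherited from $T_0$. From now on, *node*, *child* and *ancestor* refer to $T$, and $p(X)$ denotes the parent of $X$ in $T$. The leaves of $T$ are the vertices of $G$. If $Z$ is not a leaf, the sets of its children partition $V_Z$.

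For a non-root node $X$, define
$$\operatorname{Err}(X)=\Big(\bigcup_{a\in V_X}\big(N(a)\,\triangle\,\sigma(p(X))\big)\Big)\setminus V_X .$$
Thus, for $a\in V_X$ and $w\notin V_X\cup\operatorname{Err}(X)$,
$$aw\in E\iff w\in\sigma(p(X)). \tag{4}$$

**Lemma 7.** *The set $\operatorname{Err}(X)$ meets at most $k-1$ parts of $\mathcal P_{t(X)}$.*

*Proof.* Let $X=(i,A)$, and choose $z$ with $A\subseteq B^1_{i+1}(z)$. The nodes of $T_0$ strictly between $X$ and $p(X)$ are not anchored. Lemma 6 therefore gives $\sigma(p(X))=\sigma(i+1,A^+)$. By (2),
$$\operatorname{Err}(X)\subseteq\bigcup_{a\in A}B^1_{i+1}(a)\subseteq B^2_{i+1}(z).$$
This ball meets at most $k$ parts of $\mathcal P_i$. One of them is $A$, which is disjoint from $\operatorname{Err}(X)$. ∎

### Step 2: colouring the edges

Fix a linear order $\prec$ on the nodes such that $t(X)<t(Y)$ implies $X\prec Y$. In particular, every node precedes its proper ancestors.

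Distinct vertices $u,v$ lie below two distinct children of their lowest common ancestor. The later of these two children in $\prec$ is the *owner* of the pair, denoted $\operatorname{own}(u,v)$.

**Lemma 8.** *Let $X$ be a non-root node and let $B\in\mathcal P_{t(X)}$ with $B\neq V_X$. All pairs $ab$ with $a\in V_X$ and $b\in B$ have the same owner $O$, and $O\succeq X$.*

*Proof.* If $Y\succeq X$, then $t(Y)\ge t(X)$, so $V_Y$ either contains $B$ or is disjoint from $B$.

Let $Z$ be the lowest ancestor of $X$ whose set meets $B$. Then $Z\ne X$ and $B\subseteq V_Z$. Let $Y$ be the child of $Z$ on the path to $X$, so $Y\succeq X$ and $V_Y\cap B=\varnothing$. Every pair under consideration has lowest common ancestor $Z$.

If the set of some child $Y'\succ Y$ of $Z$ meets $B$, then it contains $B$, and all the pairs have owner $Y'$. Otherwise they all have owner $Y$. ∎

For a non-root node $X$, put
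$$F(X)=\{\operatorname{own}(a,w): a\in V_X,\ w\in\operatorname{Err}(X)\},$$
and let $F$ be empty at the root. By Lemmas 7 and 8, $|F(X)|\le k-1$, and every $Y\in F(X)$ satisfies $Y\succeq X$.

Colour the non-root nodes in decreasing order of $\prec$, choosing $\varphi(X)\in\{1,\dots,2k-1\}$ so that
$$\varphi(X)\neq\varphi(Y)\qquad\text{for all }Y\in\big(F(X)\cup F(p(X))\big)\setminus\{X\}. \tag{5}$$
This is possible because there are at most $2k-2$ such nodes $Y$, and all of them have already been coloured.

Let $G_c$ be the spanning subgraph of $G$ formed by the edges whose owner has colour $c$. The graphs $G_1,\dots,G_{2k-1}$ partition $E$.

### Step 3: each colour class is perfect

Fix $c$. Call a node *active* if it has a child of colour $c$. The lowest common ancestor of the ends of any edge of $G_c$ is active.

**Lemma 9.** *Let $Z$ be active.*

*(a) The set $V_Z$ is a module of $G_c$.*

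*(b) In $G_c$, the sets of the children of $Z$ of colour $c$ are either pairwise complete or pairwise anticomplete.*

*Proof.* (a) We may assume that $Z$ is not the root. Let $X$ be a child of $Z$ of colour $c$, and let $w\notin V_Z$. By Lemma 8, all pairs $aw$ with $a\in V_Z$ have the same owner $O$, and $O\succeq Z\succ X$.

If $\varphi(O)\neq c$, then $w$ has no $G_c$-neighbour in $V_Z$. If $\varphi(O)=c$, then (5), applied to $X$, gives $O\notin F(Z)$. Hence $w\notin\operatorname{Err}(Z)$. By (4), $w$ is complete or anticomplete to $V_Z$ in $G$. The graphs $G$ and $G_c$ agree on these pairs, so the same holds in $G_c$.

(b) Let $X\prec X'$ be children of $Z$ of colour $c$, and let $a\in V_X$ and $b\in V_{X'}$. The owner of $ab$ is $X'$. By (5), $X'\notin F(X)$, so $b\notin\operatorname{Err}(X)$. By (4),
$$ab\in E(G_c)\iff ab\in E\iff b\in\sigma(Z).$$
By (3), the last condition has the same truth value for all $b\in V_Z$. ∎

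We now prove, by induction from the leaves, that $G_c[V_Z]$ is perfect for every node $Z$. This is clear for a leaf. If $Z$ is neither a leaf nor active, then $G_c[V_Z]$ is the disjoint union of the graphs induced by its children, and so is perfect.

Suppose that $Z$ is active. Among the proper descendants of $Z$ that are active or are leaves, let $\mathcal M$ be the set of those maximal in the ancestor relation. The sets $V_M$, for $M\in\mathcal M$, partition $V_Z$. Each is a module of $G_c$, by Lemma 9(a) or because it is a singleton. Each induces a perfect graph, by induction. Let $Q$ be the quotient graph on $\mathcal M$. Two distinct members of $\mathcal M$ are related as follows.

- If they lie below the same child of $Z$, then their lowest common ancestor is not active, by maximality. So they are non-adjacent in $Q$.
- If they lie below distinct children, neither of colour $c$, then the pairs between them have an owner not of colour $c$. So they are non-adjacent in $Q$.
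- If they lie below distinct children, both of colour $c$, then by Lemma 9(b) their adjacency depends only on $Z$.

Here "below" allows equality. Thus the members below children not of colour $c$ form an independent set, and the remaining members induce an edgeless or complete multipartite graph. By Lemma 5, $Q$ is perfect. By the substitution theorem, so is $G_c[V_Z]$.

Taking $Z$ to be the root shows that $G_c$ is perfect. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

A *binary hierarchy* on $V$ is a laminar family of nonempty sets, containing $V$ and all singletons, in which every non-singleton member is the disjoint union of two members, its *children*. For a member $A$ and a vertex $w\notin A$, let $A\vee w$ be the smallest member containing $A\cup\{w\}$. Write $u\vee v$ for $\{u\}\vee v$, and put
$$D(A)=\{A\vee w: w\text{ splits }A\}.$$

**Lemma 10.** *If $V(G)$ has a binary hierarchy with $|D(A)|\le d$ for all members $A$, then $E(G)$ can be partitioned into $d+1$ comparability graphs.*

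*Proof.* Colour the members greedily from the top with $d+1$ colours, so that the colour of $A$ differs from that of every member of $D(A)$. Call the two children of each non-singleton member left and right. Give an edge $uv$ the colour of $u\vee v$, and orient it from the left child of $u\vee v$ to the right child.

We check that each colour class is transitively oriented. Suppose that $u\to v$ and $v\to w$ have the same colour, and put $A=u\vee v$ and $B=v\vee w$. These members both contain $v$, so they are nested. They are distinct, since $v$ is in the right child of $A$ and in the left child of $B$.

Suppose that $A\subsetneq B$; the other case is symmetric. Then $A$ lies in the left child of $B$, so $A\vee w=u\vee w=B$. Since $A$ and $B$ have the same colour, $w$ does not split $A$. As $w$ is adjacent to $v$, it is adjacent to $u$. The edge $uw$ has the colour of $B$ and is oriented $u\to w$. ∎

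If $B$ is a member disjoint from $A$, then $A\vee w$ is the same for all $w\in B$, by laminarity. So $|D(A)|\le d$ whenever the vertices splitting $A$ are covered by $d$ members disjoint from $A$.

**Twin-width.** A graph has twin-width at most $k$ if one can pass from the partition into singletons to $\{V\}$, merging two parts at a time, so that at all times each part is complete or anticomplete to all but at most $k$ other parts. The parts that occur form a binary hierarchy. The preceding observation gives $|D(A)|\le k$, so Lemma 10 gives $q=k+1$.

**Clique-width.** A graph has clique-width at most $k$ if it is built by an expression with $k$ labels and the following operations:

- create a labelled vertex;
- take the disjoint union of two labelled graphs;
- rename one label to another;
- add all edges between two distinct labels.

By adding renamings, assume that all vertices end with the same label. The nonempty label classes of all subexpressions then form a binary hierarchy, since a new non-singleton class only arises as the union of two earlier classes.

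Let $A$ be a label class of a subexpression. Later operations treat all vertices of $A$ alike, so no vertex outside this subexpression splits $A$. The vertices splitting $A$ therefore lie in its at most $k-1$ other label classes. Lemma 10 gives $q=k$.

**Rank-width.** A graph has rank-width at most $k$ if there is a rooted binary tree with leaf set $V$ such that, for the set $V_x$ of leaves below any node $x$, the $V_x\times(V\setminus V_x)$ adjacency matrix has rank at most $k$ over $\mathbb F_2$.

For each node $x$ with parent $y$, form a chain of *states* $(V_x,C)$, in which $C$ shrinks one vertex at a time from $V\setminus V_x$ to $V\setminus V_y$. The last state of this chain is followed by the state $(V_y,V\setminus V_y)$. The root has the single state $(V,\varnothing)$.

The *classes* of a state $(S,C)$ are the classes of vertices of $S$ with equal neighbourhoods in $C$. A class of a state with predecessors is the union of at most two classes of its immediate predecessors. Hence all the classes together form a binary hierarchy.

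We claim that, for a state $(S,C)$ and $a\in S$, the vertices of $S$ outside the class of $a$ enter that class at no more than $k$ distinct later states. Indeed, the rows of the $S\times C$ adjacency matrix span a space of dimension at most $k$. As the column set shrinks, the subspace of vectors vanishing on it grows strictly at most $k$ times. A vertex $w\in S$ enters the class of $a$ exactly when the difference of their rows enters this subspace. This proves the claim.

Now let $A\ne V$ be a class of a state $(V_x,C)$, let $y$ be the parent of $x$, and fix $a\in A$. For $w\notin A$, the member $A\vee w$ is the class of $a$ at the state where $w$ enters it. A vertex splitting $A$ is outside $C$, and hence in $V_y$. By the claim, those in $V_x$ contribute at most $k$ members to $D(A)$. Those in $V_y\setminus V_x$ enter either at $(V_y,V\setminus V_y)$ or, by the claim again, at one of at most $k$ later states. Thus $|D(A)|\le2k+1$, and Lemma 10 gives $q=2k+2$. ∎

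## 4. Proof of Theorem 3

The construction is in the spirit of Zykov's graphs [Z] and the twincut graphs of [BBDGTT], with a whole graph attached to each branch in place of a single vertex. Write $\operatorname{cw}$ for clique-width.

**Lemma 11.** *For any graphs $H$ and $J$, there is a graph $Z$ with*
$$\chi(Z)\ge\chi(H)+\chi(J),\qquad \omega(Z)=\max\{\omega(H),\omega(J)+1\},$$
$$\operatorname{cw}(Z)\le\max\{\operatorname{cw}(H)+2,\operatorname{cw}(J)\}.$$

*Proof.* Let $Z_0=J$, and call all its vertices *terminals*. To form $Z_{j+1}$, take a copy of $H$ and, for each vertex $v$ of it, a separate copy of $Z_j$. Join $v$ to all terminals of its own copy of $Z_j$. The terminals of $Z_{j+1}$ are the terminals of these copies. Let $h=\chi(H)$ and $Z=Z_h$.

*Clique number.* The non-terminals induce a disjoint union of copies of $H$, and the terminals induce a disjoint union of copies of $J$. Each such copy of $J$ is complete to an independent set of $h$ non-terminals, one from each level, and has no other outside neighbours. This gives the formula for $\omega(Z)$.

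*Chromatic number.* Fix a proper colouring. Choose a vertex $v_1$ in the top copy of $H$ and pass to its copy of $Z_{h-1}$. Choose $v_2$ in the top copy of $H$ there, and continue. Every copy of $H$ uses at least $h$ colours, so $v_1,\dots,v_h$ can be chosen with distinct colours. We end in a copy of $J$ complete to all of them. It needs $\chi(J)$ further colours.

*Clique-width.* Fix an expression for $H$ with $\operatorname{cw}(H)$ labels, and two further labels $\tau,\delta$. We build each $Z_j$ with its terminals labelled $\tau$ and its other vertices labelled $\delta$. For $Z_0$, build $J$ using any $\operatorname{cw}(J)$ of the available labels, and rename them all to $\tau$.

For $Z_{j+1}$, follow the expression for $H$. Whenever it creates a vertex with label $\ell$, take the disjoint union of that vertex with a copy of $Z_j$, and add all edges between $\ell$ and $\tau$. The operations of the expression for $H$ do not involve $\tau$ or $\delta$. At the end, rename all labels of $H$ to $\delta$. ∎

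Put $G_{1,w}=K_w$ and $G_{s,1}=K_1$. For $s,w\ge2$, obtain $G_{s,w}$ from Lemma 11 with $H=G_{s-1,w}$ and $J=G_{s,w-1}$. By induction, $\omega(G_{s,w})=w$, $\operatorname{cw}(G_{s,w})\le2s$, and
$$\chi(G_{s,w})\ge\binom{w+s-2}{s-1}+\binom{w+s-2}{s}=\binom{w+s-1}{s}.$$

Rank-width is at most clique-width [OS]. The remaining assertions of Theorem 3 follow from the next lemma. Comparisons of this kind are known (see [DT, BCL]); we include a proof to fix the constants.

**Lemma 12.** *If $\operatorname{cw}(G)\le q$, then $\operatorname{mw}_r(G)\le q$ for every $r$, and $G$ has twin-width at most $2q-2$.*

*Proof.* Take an expression with $q$ labels that ends with a single label. Create all its vertices, and then perform the other operations one at a time, from the bottom up. Between operations we have a collection of completed subexpressions whose vertex sets partition $V$. Let the parts be their label classes, and let the resolved pairs be all pairs within a common subexpression.

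Perform each disjoint union in two steps. First merge equally labelled classes, without resolving any pair. Then resolve the pairs between the two operands, without merging any parts.

The adjacency of an unresolved pair is decided entirely by later operations, so it depends only on the parts containing its ends. We therefore obtain a merge sequence. Each component of $(V,R_{i+1})$ meets at most $q$ parts of $\mathcal P_i$, including in both steps of a union. Hence $\operatorname{mw}_r(G)\le q$.

For twin-width, perform the merges in each union one at a time. Parts in different subexpressions are complete or anticomplete to each other, where the union being processed counts as one subexpression. After any merge, every subexpression has at most $2q-1$ parts. So the twin-width is at most $2q-2$. ∎

## 5. Proof of Theorem 4

Our examples are the line digraphs of Burling's graphs [B]. We first present Burling's construction in terms of intervals.

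All intervals are closed, bounded and of positive length. Write $I\Subset J$ if $I$ lies in the interior of $J$. An *interval system* is a finite digraph with an interval $I_a$ for each vertex $a$, such that:

- **(B1)** If $(a,b)$ is an arc, then $I_a\Subset I_b$.
- **(B2)** Distinct in-neighbours of a vertex have disjoint intervals.

Colourings of a digraph refer to its underlying graph.

**Lemma 13.** *For every $n$, there is an interval system of chromatic number at least $n$.*

*Proof.* A *probe* is a pair $(J,S)$, where $J$ is an interval and $S$ is a set of vertices, such that for every $b\in S$ we have $J\Subset I_b$ and $J$ is disjoint from the intervals of all in-neighbours of $b$. We construct a system and a finite family of probes with pairwise disjoint intervals, such that every proper colouring uses at least $n$ colours on the set $S$ of some probe.

For $n=1$, take one vertex $b$ and one probe $(J,\{b\})$.

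Given the construction for $n$, take one *outer* copy of it. For each outer probe $(J,S)$, take a new *inner* copy, scaled and translated so that all its intervals lie in $J$. For each probe $(J',S')$ of this inner copy, do the following.

- Choose disjoint intervals $K,I\subseteq J'$ and an interval $K'\Subset I$.
- Add a vertex $x$ with $I_x=I$, and arcs from $x$ to all vertices of $S'$.
- Create the pairs $(K,S\cup S')$ and $(K',S\cup\{x\})$.

The pairs just created form the new family. Their intervals are pairwise disjoint.

Condition (B1) clearly holds. Only inner vertices gain in-neighbours. The new in-neighbours of an inner vertex $b$ have intervals inside distinct probes whose sets contain $b$. These intervals are disjoint from one another and from those of the old in-neighbours of $b$, so (B2) holds.

The new pairs are probes. The conditions for $b\in S$ hold because $K,K'\subseteq J$ and $b$ gains no in-neighbour. The conditions for $b\in S'$ hold because $K\subseteq J'$ and $K$ avoids the intervals of all added vertices $x$. Finally, $K'\Subset I_x$ and $x$ has no in-neighbour.

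Consider a proper colouring. Some outer probe $(J,S)$ has at least $n$ colours on $S$. Some probe $(J',S')$ of its inner copy has at least $n$ colours on $S'$. If $S\cup S'$ has at least $n+1$ colours, we are done. Otherwise $S$ and $S'$ have the same set of $n$ colours. The corresponding vertex $x$ avoids all of them, so $S\cup\{x\}$ has $n+1$ colours. ∎

Let $D$ be an interval system with $\chi(D)\ge n\ge2$. Conditions (B1) and (B2) survive small perturbations, so we may assume that all endpoints of the intervals $I_a$ are distinct.

Let $L$ be the graph whose vertices are the arcs of $D$ and whose edges are the pairs $\{(a,b),(b,c)\}$. Write $O_a$ for the set of arcs with tail $a$. The first two properties below are standard for line digraphs; see [HE].

**$L$ is triangle-free.** By (B1), $D$ is acyclic. Thus the orientation $(a,b)\to(b,c)$ of $L$ is acyclic, and a triangle would have the form $e\to f$, $f\to g$, $e\to g$. Both ends of $f$ would then equal the head of $e$. This is impossible, since $D$ has no loops.

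**$\chi(L)\ge\log_2n$.** Given a proper colouring of $L$, assign to each vertex $a$ of $D$ the set of colours used on $O_a$. For an arc $(a,b)$, its colour occurs on $O_a$ and not on $O_b$. This is therefore a proper colouring of $D$, and $2^{\chi(L)}\ge n$.

**$\operatorname{mw}_1(L)\le4$.** Let $x_1<\dots<x_N$ be the endpoints of the intervals $I_a$. At *stage* $i$, for $1\le i\le N+1$, call a vertex $a$ of $D$ *waiting*, *open* or *closed* according as zero, one or two endpoints of $I_a$ belong to $\{x_1,\dots,x_{i-1}\}$. Omitting empty sets, let $\mathcal P_i$ consist of:

- a singleton for each arc with a waiting tail;
- the set $O_a$ for each open vertex $a$;
- one set $\Gamma_i$ containing all arcs with a closed tail.

Let $R_i$ consist of the edges $\{(a,b),(b,c)\}$ of $L$ for which $a$ is not waiting at stage $i$.

The partitions become coarser, starting with singletons and ending with one part, and the sets $R_i$ increase. To check condition 3, consider an unresolved edge $\{(a,b),(b,c)\}$. The vertex $a$ is waiting, so $(a,b)$ forms a singleton part. By (B1), $b$ is not closed, so the part containing $(b,c)$ is a subset of $O_b$. These two parts are therefore complete to each other. Hence we have a merge sequence.

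Now fix $i\le N$ and an arc $e=(a,b)$. The ball $B^1_{i+1}(e)$ contains only the following vertices of $L$.

1. The arc $e$ itself, which lies in one part of $\mathcal P_i$.
2. Arcs of $O_b$, provided that $a$ is not waiting at stage $i+1$. In that case (B1) shows that $b$ is not waiting at stage $i$. So $O_b$ lies in one part of $\mathcal P_i$.
3. Arcs $(z,a)$ with $z$ closed at stage $i$. They all lie in $\Gamma_i$.
4. Arcs $(z,a)$ with $z$ neither closed at stage $i$ nor waiting at stage $i+1$. For such $z$ we have $x_i\in I_z$. By (B2), there is at most one such arc.

The ball thus meets at most four parts of $\mathcal P_i$. This proves Theorem 4. ∎

## 6. Concluding remarks

When $\omega$ is fixed and $k$ grows, the bound (1) remains smaller than that of Theorem 1. In that regime, Theorem 3 shows that $\Omega(k^{\omega-1})$ colours can be necessary, so the exponent of $k$ in (1) is optimal up to a factor of 2.

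We have not determined the leading constants of the exponents $e(k)$. Our results also do not settle χ-boundedness for bounded flip-width, which is conjectured in [DT] to be equivalent to bounded merge-width.
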